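# Serre's uniformity question when the field of moduli has a cyclic subfield

Claude

*Autonomous unpublished manuscript*

*Abstract.* Let $K$ be an imaginary quadratic field or a cyclic number field of degree greater than 2. Let $E$ be an elliptic curve over a number field of degree $d$, with $K\subseteq\mathbf Q(j(E))$. We prove that if Galois acts on $E[p]$ through the normaliser of a Cartan subgroup, split or non-split, then $p\ll_{K,\epsilon}d^{2+\epsilon}$. We also answer Serre's uniformity question for all curves with irrational $j$-invariant over abelian fields of odd degree, and over imaginary quadratic fields of class number greater than 1.

*Mathematics Subject Classification:* 11G05, 11F67, 11F80, 11G18, 14G40.

## 1. Introduction

Let $E$ be an elliptic curve without complex multiplication over a number field $F$. For a prime number $p$, let $\rho_{E,p}\colon\mathrm{Gal}(\bar F/F)\to\mathrm{GL}_2(\mathbf F_p)$ be the representation on $E[p]$. Serre [26] proved that $\rho_{E,p}$ is surjective for all large $p$, and asked whether the threshold can be taken to depend on $F$ only.

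For $F=\mathbf Q$, Mazur [21] excluded Borel subgroups as images, and Bilu and Parent [1] excluded normalisers of split Cartan subgroups. Both proofs need a quotient of rank zero of a modular Jacobian. For normalisers of non-split Cartan subgroups, all the relevant $L$-functions have sign $-1$, so no such quotient is expected.

Uniform results in the non-split case have therefore relied on an additional isogeny. Lemos [20], building on Darmon and Merel [5], treated curves over $\mathbf Q$ with a rational cyclic isogeny. The closest predecessor of this article is the work of Le Fourn [19], building on Ellenberg [9]. It treats curves over an imaginary quadratic field that are isogenous to their conjugate, using the fact that an odd quadratic twist changes the sign. For images in the Cartan subgroup itself over such fields, see Florit [11].

Here we dispense with the isogeny, and we let the base field vary. The method is to combine lower bounds on Green functions of modular curves with the functional equation of cusp forms.

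**Theorem 1.1.** *Let $K$ be an imaginary quadratic field or a cyclic extension of $\mathbf Q$ of degree greater than 2, and let $\epsilon>0$. There is an effectively computable constant $C=C(K,\epsilon)$ with the following property. Let $E$ be an elliptic curve without complex multiplication over a number field $F$ of degree $d$, and suppose that $K\subseteq\mathbf Q(j(E))$.*

*(a) If the image of $\rho_{E,p}$ lies in the normaliser of a split or non-split Cartan subgroup, then $p\le Cd^{2+\epsilon}$.*

*(b) If there is an isogeny $E\to E'$ of degree $p$ over $F$, then $p\le Cd^{4+\epsilon}$, unless $K$ is quadratic and $j(E')$ is Galois conjugate to $j(E)$.*

**Corollary 1.2.** *Let $F$ be an abelian number field of odd degree, or an imaginary quadratic field of class number greater than 1. There is a constant $C_F$ such that $\rho_{E,p}$ is surjective for every elliptic curve $E$ over $F$ with $j(E)\notin\mathbf Q$ and every prime $p>C_F$. For the nine imaginary quadratic fields of class number 1, the same holds with "surjective or reducible" in place of "surjective".*

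Our main concern is the non-split case of (a). The other cases come out of the same proof and are needed for the corollary. We obtain nothing for curves with $j(E)\in\mathbf Q$.

*Remark.* Turcas [30] has deduced a positive answer to Serre's question, with ineffective constants, from the Bombieri–Lang conjecture, of which a proof has been announced. He also reports [30, §1.4] that Alpöge has announced a bound $p\ll d^4$ for all curves without complex multiplication, in an archive that omits the proofs. That bound would contain Theorem 1.1(b) and Corollary 1.2, but not Theorem 1.1(a). We use none of these announcements.

*Remark.* Parent [24] proposed bounding heights on modular curves by combining Arakelov theory with quotients of rank zero. Assuming Brumer's conjecture, he obtained the bound $O(p^5\log p)$ for quadratic points of $X_0(p)$ not coming from $X_0^+(p)(\mathbf Q)$, by means of an arithmetic Bézout theorem. We work instead with generating series of height pairings, as Gross and Zagier [12] do for Heegner points. We need no lower bound on the dimension of the quotient.

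## 2. Notation and statement of results

All implied constants are effectively computable. They are absolute unless a subscript indicates otherwise.

### 2.1. Modular curves

Let $p\ge13$ be a prime number. Throughout, $X$ is one of the following three smooth, projective, geometrically connected curves over $\mathbf Q$. Each comes with an involution $w$, a map $j\colon X\to\mathbf P^1$ of degree $n$, and an integer $N$.

| $X$ | level structure on $E$ | $w$ | $n$ | $N$ |
|---|---|---|---|---|
| $X_0(p)$ | a line in $E[p]$ | Fricke involution | $p+1$ | $p$ |
| $X_{\rm s}(p)$ | an ordered pair of distinct lines in $E[p]$ | exchanges the lines | $p(p+1)$ | $p^2$ |
| $X_{\rm ns}(p)$ | a line in $E[p]\otimes\mathbf F_{p^2}$ not defined over $\mathbf F_p$ | conjugates the line | $p(p-1)$ | $p^2$ |

In all cases $N/2\le n\le2N$. We call a point of $X(\bar{\mathbf Q})$ *non-special* if it is neither a cusp nor a CM point.

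Let $U$ be the set of points above $0$, $1728$ and $\infty$ at which $j$ is unramified. These correspond to the level structures fixed by the local monodromy. A non-trivial Möbius transformation has at most two fixed points, and only one if it is unipotent, so $\#U\le5$.

### 2.2. Heights

For $x\in X(\bar{\mathbf Q})$, let $h(x)$ be the absolute logarithmic Weil height of $j(x)$, with $h(x)=0$ at the cusps. Suppose the curves underlying $x$ and $z$ are related by an isogeny of degree $m$. Then their Faltings heights differ by at most $\frac12\log m$, and the comparison of heights in [28] gives
$$h(z)\ll h(x)+\log(2m).\tag{2.1}$$

Let $J$ be the Jacobian of $X$. We equip $V=J(\bar{\mathbf Q})\otimes\mathbf C$ with the Hermitian Néron–Tate pairing $\langle\ ,\ \rangle$. It is positive definite and invariant under the group
$$\mathcal G=\mathrm{Gal}(\bar{\mathbf Q}/\mathbf Q)\times\langle w\rangle.$$

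We regard a point $x$ as an element of $V$ by taking the class of $x-\frac1nj^*(\infty)$. Every fibre of $j$ then sums to zero. By the Manin–Drinfeld theorem every cusp is zero in $V$. Hence the map $X(\bar{\mathbf Q})\to V$ is compatible with all correspondences that preserve the cusps.

### 2.3. Hecke correspondences

For $p\nmid m$, let $T_m$ send a point to the sum of its quotients by all subgroups of order $m$, with the induced level structures. For $m=pk$ we make the following definitions.

- On $X_0(p)$, we restrict the sum to subgroups meeting the given line trivially. This is the usual operator, which we also write as $T^0_m$. We write $w^0$ for the involution of $X_0(p)$.
- On $X_{\rm ns}(p)$, we put $T_{pk}=0$.
- On $X_{\rm s}(p)$, let $\pi_1,\pi_2\colon X\to X_0(p)$ be the maps that keep the first and the second line, respectively. We put
$$T_{pk}=\pi_2^*\,w^0\,T^0_k\,\pi_{1*}+\pi_1^*\,w^0\,T^0_k\,\pi_{2*}.$$

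In all cases $T_m$ is effective, is defined over $\mathbf Q$, and has degree at most $2\sigma_1(m)$, where $\sigma_1$ is the sum of divisors.

For non-special $x$, let $\nu_m(x,z)$ be the multiplicity of $z$ in $T_mx$. The divisor $T_mx$ is reduced or a sum of two reduced divisors, so $\nu_m(x,z)\le2$. Moreover, $\nu_m(x,z)=0$ unless there is an isogeny of degree $m$ between the underlying curves. For $M>0$ we write
$$\theta_M(x,z)=\sum_{m\ge1}\nu_m(x,z)e^{-2\pi m/M}.$$

### 2.4. Green functions

For a place $v$ of $\mathbf Q$, let $X_v$ be the analytification of $X$ over $\mathbf C_v$, in the sense of Berkovich if $v$ is finite. For potential theory at finite places we refer to Zhang [31] and Thuillier [29]. We normalise $dd^c$ by $dd^c\log|f|_v=\delta_{\operatorname{div}f}$.

On $\mathbf P^1$ we take the uniform probability measure on the unit circle if $v=\infty$, and the Dirac measure at the Gauss point otherwise. Let $\mu_v$ be $1/n$ times its pull-back under $j$, and let $S_v$ be the support of $\mu_v$. The Green function $G_v=G^X_v$ is the symmetric function determined by
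$$dd^cG_v(\cdot,y)=\mu_v-\delta_y\quad\text{and}\quad\int G_v(\cdot,y)\,\mu_v=0.$$
We extend it bilinearly to divisors.

The same definition applies to any finite cover of the $j$-line. If $\pi\colon X'\to X''$ is a morphism of such covers, the defining properties give
$$G^{X'}_v(x,\pi^*y)=G_v^{X''}(\pi x,y).\tag{2.2}$$
On the $j$-line itself, $G_v(a,b)=\log^+|a|_v+\log^+|b|_v-\log|a-b|_v$.

For distinct points $x,y$ defined over a number field $F$, we put
$$G(x,y)=\frac1{[F:\mathbf Q]}\sum_v\ \sum_{\iota\colon F\to\mathbf C_v}G_v(\iota x,\iota y).$$
For divisors $D,D'$ of degree 0 with disjoint supports, the theorem of Faltings and Hriljac gives $\langle D,D'\rangle=-G(D,D')$; see [10] and [31]. We apply this to $x-\frac1nj^*(a)$ and $y-\frac1nj^*(b)$ for general $a$ and $b$. By (2.2) and the product formula,
$$\langle x,y\rangle=\frac{h(x)+h(y)}n-G(x,y)\qquad(x\ne y).\tag{2.3}$$

### 2.5. The main result

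We view Dirichlet characters as characters of $\mathrm{Gal}(\bar{\mathbf Q}/\mathbf Q)$.

**Theorem 2.1.** *There is an absolute constant $c$ such that the following holds. Let $\chi$ be a primitive Dirichlet character of conductor $q$, let $\eta\in\{\pm1\}$, and let $0<\delta<1/4$. Let $\psi$ be the character of $\mathcal G$ that extends $\chi$ and sends $w$ to $\eta$. Let $P\in X(\bar{\mathbf Q})$ be non-special, and assume:*

*(i) the orbit $\Omega=\mathcal GP$ has at most $N^{1/4-\delta}$ elements;*

*(ii) $\psi$ is trivial on the stabiliser of $P$;*

*(iii) either $\chi$ is not real, or $\eta\chi(-N)=-1$.*

*If $p$ exceeds an effectively computable constant depending only on $q$ and $\delta$, then $h(P)\le c\log p$.*

## 3. Tools

### 3.1. The functional equation

**Lemma 3.1.** *The space $V$ is a finite direct sum of simultaneous eigenspaces for $w$ and the $T_m$. On an eigenspace where $w=\eta$, the eigenvalues of the $T_m$ are the Fourier coefficients of a form $g\in S_2(\Gamma_0(N))$ satisfying*
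$$g(-1/(N\tau))=\eta N\tau^2g(\tau).$$
*Either $g$ is a newform $f$ of level $N$, or $X=X_{\rm s}(p)$ and $g(\tau)=f(\tau)+\eta\eta_f\,pf(p\tau)$, where $f$ is a newform of level $p$ with Fricke eigenvalue $\eta_f$.*

*Proof.* For $X_0(p)$ this is classical.

For $X_{\rm ns}(p)$ we use the theorem of Chen and Edixhoven ([4], [6]; see [18, Theorem 1.11]). It says that the Jacobians of $X$ and $X/w$ are isogenous over $\mathbf Q$ to the new parts of $J_0(p^2)$ and $J_0^+(p^2)$, compatibly with the $T_m$ for $p\nmid m$. By multiplicity one, $w$ acts on the part belonging to $f$ by the Fricke eigenvalue of $f$. Newforms on $\Gamma_0(p^2)$ have $a_m=0$ for $p\mid m$, which agrees with our definition of $T_m$.

The curve $X_{\rm s}(p)$ is isomorphic to $X_0(p^2)$, with $w$ corresponding to the Fricke involution. The new part is killed by $\pi_{1*}$ and $\pi_{2*}$, hence by $T_{pk}$. The old part is spanned by vectors $e=\pi_1^*e_0+\eta\pi_2^*e_0$, where $e_0$ belongs to a newform $f$ of level $p$. On $J_0(p)$ we have $\pi_{i*}\pi_i^*=p$ and $\pi_{1*}\pi_2^*=\pi_{2*}\pi_1^*=-1$. Therefore
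$$we=\eta e\quad\text{and}\quad T_{pk}e=\eta_f(\eta p-1)a_k(f)\,e.$$
Since $a_{pk}(f)=-\eta_fa_k(f)$, this eigenvalue is $a_{pk}(g)$. Finally, the Fricke involution of level $p^2$ exchanges $f(\tau)$ and $\eta_f\,pf(p\tau)$. ∎

In particular, we have on $V$
$$T_kT_m=\sum_{b\mid(k,m)}b\,T_{km/b^2}\qquad(p\nmid k).\tag{3.1}$$

Taking $\tau=i/M$ in the lemma gives $g(i/M)+\eta(M^2/N)\,g(iM/N)=0$. Hence, for non-special $x$ and every point $y$,
$$\sum_z\theta_M(x,z)\langle z,y\rangle+\frac{M^2}N\sum_z\theta_{N/M}(x,z)\langle z,wy\rangle=0.\tag{3.2}$$
All the weights in this identity are non-negative. The sums are initially ordered by the index $m$ of $T_m$. For $1\le M\le N$, the only range we use, their positive parts converge by (4.2) below, so they converge absolutely.

### 3.2. Twisted $L$-values

We use Kato's theorem in the following form. Let $f$ be a newform of weight 2 on $\Gamma_0(N')$, and let $\chi$ be primitive of conductor prime to $N'$. If $L(f,\chi,1)\ne0$, then the subspace of $J_0(N')(\bar{\mathbf Q})\otimes\mathbf C$ on which the Hecke algebra acts through $f$ and Galois acts through $\chi$ is zero.

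This is [16, Corollary 14.3], applied to the abelian variety attached to $f\otimes\chi$, which is the corresponding isogeny factor of a Weil restriction of $A_f$. By Shimura [27], the non-vanishing passes to all conjugates of $f\otimes\chi$, including $f\otimes\bar\chi$.

Suppose $p\nmid q$, and let $\tau(\chi)$ be the Gauss sum. We put
$$Q=q\sqrt N,\qquad\varrho=-\eta\chi(N)\tau(\chi)^2/q,\qquad\alpha(m)=\bigl(\chi(m)+\varrho\bar\chi(m)\bigr)e^{-2\pi m/Q}.$$
Then $|\varrho|=1$, and $\varrho=-\eta\chi(-N)$ if $\chi$ is real.

**Lemma 3.2.** *If $\mathcal G$ acts on $D\in V$ through $\psi$, then $\sum_{m\ge1}\frac{\alpha(m)}mT_mD=0$.*

*Proof.* The eigenspaces of Lemma 3.1 are stable under $\mathcal G$, so we may assume that $D$ lies in one of them. By the functional equation of the twist of $g$ [13, §7.3], the series acts on it as the scalar $L(g,\chi,1)$. This is a multiple of $L(f,\chi,1)$. If it is non-zero, then $D=0$ by Kato's theorem. ∎

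### 3.3. Isogenies between conjugate points

Let $x$ be non-special. Suppose that $z$ is the image of $x$, with its level structure, under a cyclic isogeny of degree $m_0$ prime to $p$. This degree is unique, and we put $\kappa(x,z)=m_0^{-1/2}$. If there is no such isogeny, we put $\kappa(x,z)=0$. The function $\kappa$ is symmetric and $\mathcal G$-invariant.

**Lemma 3.3.** *For $0<M\le N$ we have*
$$-2\le\theta_M(x,z)-\sqrt{M/8}\;\kappa(x,z)\le\sqrt{M/p}.$$

*Proof.* For $p\nmid m$, the multiplicity $\nu_m(x,z)$ is 1 if $\kappa(x,z)\ne0$ and $m=m_0k^2$, and it is 0 otherwise. For any $a>0$, the sum $\sum_{k\ge1}e^{-2\pi ak^2/M}$ lies between $\sqrt{M/(8a)}-1$ and $\sqrt{M/(8a)}$. For $a=m_0$, omitting the $k$ divisible by $p$ removes at most 1.

The multiples $m$ of $p$ with $\nu_m(x,z)\ne0$ lie in one square class. They are therefore of the form $m_1k^2$ for a fixed $m_1\ge p$, and they contribute at most $2\sqrt{M/(8p)}$. ∎

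The next lemma uses the action of Galois on isogeny trees, as in Elkies [8].

**Lemma 3.4.** *Let $\Omega$ be a $\mathcal G$-orbit of $s$ non-special points. Let $A$ be the common row sum of the matrix $(\kappa(x,z))_{x,z\in\Omega}$, and let $B$ be its least eigenvalue. For all $\epsilon>0$,*
$$1\le A\ll_\epsilon s^\epsilon\quad\text{and}\quad B\gg_\epsilon s^{-\epsilon}.$$

*Proof.* The matrix is block diagonal, with one block for each class of the equivalence relation $\kappa\ne0$. Let $\Omega'$ be such a class. The prime-to-$p$ Hecke orbit containing $\Omega'$ is the restricted product, over the primes $\ell\ne p$, of the vertex sets of $(\ell+1)$-regular trees. In terms of the tree distances $d_\ell$, we have $\kappa=\prod_\ell\ell^{-d_\ell/2}$.

The stabiliser of $\Omega'$ in $\mathcal G$ acts transitively on $\Omega'$ and isometrically on each tree. The projection $\Omega_\ell$ of $\Omega'$ to the $\ell$-th tree is thus a finite orbit. It lies on a sphere about its centre, which is a vertex or the midpoint of an edge. Consequently $d_\ell$ is an ultrametric on $\Omega_\ell$, and a ball of radius $t$ in $\Omega_\ell$ has at most $2\ell^{t/2}$ elements.

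Consider the points of $\Omega'$ that agree with a given one at all primes below $\ell$. Let $n_\ell$ be the number of their distinct $\ell$-coordinates. By transitivity, $n_\ell$ is independent of the given point, and $\prod_\ell n_\ell=\#\Omega'\le s$.

Summing over one coordinate at a time gives $A\le\prod_\ell A_\ell$, where
$$A_\ell=\min\Bigl\{1+(n_\ell-1)\ell^{-1/2},\ \sum_{t\ge0}\min(2,n_\ell\ell^{-t/2})\Bigr\}.$$
The second expression is $O(\log 2n_\ell)$. Hence $A_\ell\le n_\ell^\epsilon$ unless both $\ell$ and $n_\ell$ are bounded in terms of $\epsilon$. This proves the bound on $A$.

On $\Omega'$ we have
$$\ell^{-d_\ell/2}=(1-\ell^{-1/2})\sum_{t\ge0}\ell^{-t/2}\,\mathbf 1_{d_\ell\le t}.$$
Each $\mathbf 1_{d_\ell\le t}$ is the matrix of an equivalence relation, so it is positive semi-definite. The primes with $n_\ell>1$ separate the points of $\Omega'$. We keep only the term $t=0$ at these primes and apply Schur's product theorem. This gives $B\ge\prod_{n_\ell>1}(1-\ell^{-1/2})$. There are at most $\log_2s$ factors, so $B\gg_\epsilon s^{-\epsilon}$. ∎

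### 3.4. A mollifier

The following construction is a variant of the mollifiers used for central $L$-values, for example in [14]. Here $\mu$ is the Möbius function.

**Lemma 3.5.** *Let $Y$ be sufficiently large in terms of $q$. There are complex numbers $c_k\ll_q(\log Y)^2$, vanishing for $k>2Y^2$, such that for all positive integers $a\le Y$,*
$$\sum_b\frac{c_{ab}\chi(b)}b=\mu(a)\chi(a),\qquad\text{and}\qquad\sum_b\frac{c_{ab}\bar\chi(b)}b=0\ \text{ if }\chi\ne\bar\chi.$$

*Proof.* Put
$$c^0_k=\sum_{t\le Y/k}\frac{\mu(t)\chi(t)}t\,\mu(kt)\chi(kt).$$
These numbers are $O(\log Y)$, vanish for $k>Y$, and satisfy the first identity by Möbius inversion. For real $\chi$ we take $c_k=c_k^0$.

Otherwise, let $\zeta$ be a non-real value of $\chi$. Let $\mathcal L$ be the set of primes $\ell\in(Y,2Y]$ with $\chi(\ell)=\zeta$, so that $\#\mathcal L\gg_qY/\log Y$. For $k\le Y$ and $\ell\in\mathcal L$ put
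$$c_k=\frac{-\bar\zeta\,c^0_k}{\zeta-\bar\zeta},\qquad c_{k\ell}=\frac{\ell\,c_k^0}{(\zeta-\bar\zeta)\,\#\mathcal L},$$
and let all other coefficients be zero. For $a\le Y$, passing from $c^0$ to $c$ multiplies the first sum by $(\zeta-\bar\zeta)/(\zeta-\bar\zeta)=1$. It multiplies the second sum by $(\bar\zeta-\bar\zeta)/(\zeta-\bar\zeta)=0$. ∎

## 4. Bounds on Green functions

We first bound $G_v$ from below on all of $X_v\times X_v$. We then improve the bound near the ramification points of $j$.

**Proposition 4.1.** *We have $G_v\ge-\gamma_v/n$, where*
$$\gamma_v=0\ \ (v\ne p,\infty),\qquad\gamma_p=\frac{12p\log p}{p^2-1},\qquad0\le\gamma_\infty\ll\log p.$$

*Proof.* The function $G_v(\cdot,y)$ is superharmonic outside $S_v$. By the minimum principle in each variable, it suffices to prove the bound on $S_v\times S_v$.

*The case $v\ne p,\infty$.* The normalisation of $\mathbf P^1_{\mathbf Z[1/p]}$ in $X$ is smooth with geometrically connected fibres [17, Chapter 10]. So $S_v$ is a single point, at which $G_v$ vanishes by its normalisation.

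*The case $v=p$.* Let $X(p)$ be a geometric component of the curve of full level $p$. It is a Galois cover of the $j$-line with group $\mathrm{PSL}_2(\mathbf F_p)$, say of order $n'$. By [17, §13.7], its special fibre is a reduced union of Igusa curves indexed by $\mathbf P^1(\mathbf F_p)$. There are thus $p+1$ points above the Gauss point, and they are permuted doubly transitively.

Hence there is a real number $\gamma$ such that, on this set, $G_p^{X(p)}$ equals $-\gamma/n'$ off the diagonal and $p\gamma/n'$ on it. We will show that $\gamma=\gamma_p$. The bound for $X$ then follows from (2.2).

On $X_0(p)$, the set $S_p$ consists of two points $\zeta_\infty$ and $\zeta_0$, of masses $1/(p+1)$ and $p/(p+1)$. The cusps $\infty$ and $0$ lie in open discs attached at these points. Put $b=\gamma/(p+1)$. By (2.2) and the normalisation,
$$G_p(\zeta_0,\zeta_\infty)=-b,\qquad G_p(\zeta_\infty,\zeta_\infty)=pb,\qquad G_p(\zeta_0,\zeta_0)=b/p.$$

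The modular unit $\Phi=\Delta(p\tau)/\Delta(\tau)$ has divisor $(p-1)(\infty-0)$. So $\log|\Phi|_p$ differs from $(p-1)G_p(\cdot,0-\infty)$ by a constant. The Fourier expansion gives $|\Phi(\zeta_\infty)|_p=1$, and the relation $\Phi\circ w=p^{-12}/\Phi$ gives $|\Phi(\zeta_0)|_p=p^{12}$. Therefore
$$12\log p=(p-1)(p+2+1/p)\,b,$$
which says that $\gamma=\gamma_p$.

*The case $v=\infty$.* Write $X_\infty$ as the compactification of $\Gamma\backslash\mathbf H$, where $\Gamma\subseteq\mathrm{PSL}_2(\mathbf Z)$ is a congruence subgroup of covolume $\mathrm{vol}=\pi n/3$. As in Jorgenson and Kramer [15], we express the hyperbolic Green function through the heat kernel $K_t$:
$$g_\Gamma(x,y)=2\pi\int_0^\infty\bigl(K_t(x,y)-1/\mathrm{vol}\bigr)\,dt.$$

The value $K_1(x,x)$ is at most its analogue for $\mathrm{PSL}_2(\mathbf Z)$, so it is $O(1)$ on $S_\infty$. By Selberg [25], the non-zero spectrum lies in $[3/16,\infty)$. For $t\ge1$ and $x,y\in S_\infty$, the Cauchy–Schwarz inequality now gives
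$$|K_t(x,y)-1/\mathrm{vol}|\le e^{-3(t-1)/16}\sqrt{K_1(x,x)K_1(y,y)}\ll e^{-3t/16}.$$
We use this for $t\ge1+\frac{16}3\log n$, and $K_t\ge0$ for smaller $t$. It follows that $g_\Gamma\ge-O(n^{-1}\log n)$ on $S_\infty\times S_\infty$.

We change the measure as in Bruin [3, §3.1]. With $\phi_\Gamma(x)=\int g_\Gamma(x,\cdot)\,\mu_\infty$, we have
$$G_\infty(x,y)=g_\Gamma(x,y)-\phi_\Gamma(x)-\phi_\Gamma(y)+\int\phi_\Gamma\,\mu_\infty.$$
Indeed, the two sides have the same Laplacian away from the cusps and the same integral against $\mu_\infty$. In a local coordinate $t$ at a cusp, their difference is $O(\log\log|1/t|)$ by [2, §2.1], so its singularity there is removable.

Summing $g_\Gamma$ over a fibre of $j$ shows that $\phi_\Gamma=\frac1n\,\phi_{\mathrm{PSL}_2(\mathbf Z)}\circ j$. Hence $\phi_\Gamma=O(1/n)$ on $S_\infty$, and the bound follows. ∎

The proposition yields a form of Mumford's inequality [23] that is uniform in the level.

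**Corollary 4.2.** *For distinct $x,y\in X(\bar{\mathbf Q})$,*
$$\max\{0,\langle x,y\rangle\}\ll\frac{h(x)+h(y)+\log p}N.\tag{4.1}$$
*For non-special $x$, arbitrary $y$ and $1\le M\le N$,*
$$\sum_{z\ne y}\theta_M(x,z)\max\{0,\langle z,y\rangle\}\ll\frac{M^2}N\bigl(h(x)+h(y)+\log p\bigr).\tag{4.2}$$

*Proof.* The first bound follows from (2.3) and Proposition 4.1. The second follows from the first, from (2.1), and from $\sum_m\sigma_1(m)\log(2m)e^{-2\pi m/M}\ll M^2\log(2M)$ together with the same estimate without the logarithms. ∎

We use the following coordinates and exponents at the three branch points of $j$:
$$z_0=j,\quad z_{1728}=j-1728,\quad z_\infty=1/j;\qquad e_0=3,\quad e_{1728}=2,\quad e_\infty=p.$$
Let $\mathbf D$ be the open unit disc over $\mathbf C_v$. Put $\rho_\infty=1/1728$, and $\rho_v=|6p|_v^{c_1}$ for finite $v$, where $c_1\ge6$ is a sufficiently large absolute integer. The three discs $|z_a|_v<\rho_v$ are pairwise disjoint, and their inverse images avoid $S_v$.

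The next lemma is an instance of the splitting of covers over small discs; compare Dwork and Robba [7].

**Lemma 4.3.** *Let $a\in\{0,1728,\infty\}$, let $e=e_a$, and let $r\in\mathbf C_v$ satisfy $|r|_v=\rho_v$. Let $x\in X(\mathbf C_v)$ satisfy $z_a(x)=rt_0^e$ with $0<|t_0|_v<1$. Then there is an analytic map $\varphi\colon\mathbf D\to X_v$ with $z_a(\varphi(t))=rt^e$ and $\varphi(t_0)=x$.*

*Proof.* For $v=\infty$ this holds because the disc contains no other branch point, and all ramification indices above $a$ divide $e$.

Let $v$ be finite, and put $u=r^{1/e}t$. It suffices to find a family of elliptic curves with $z_a=u^e$ over the punctured disc whose $p$-torsion is constant. The level structure of $x$ then spreads out, and the resulting map extends over $u=0$ because $j$ is finite.

For $a=\infty$ we take the Tate curve. Its parameter lies in $z_\infty(1+z_\infty\mathbf Z[[z_\infty]])$. By the binomial series, the parameter has an analytic $p$-th root when $z_\infty=u^p$ and $|z_\infty|_v<|p|_v^2$.

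For $a=0$ and $a=1728$ we take, respectively,
$$y^2=x^3+3u(1728-u^3)x+2(1728-u^3)^2,$$
$$y^2=x^3-3(1728+u^2)x+2u(1728+u^2).$$
The $j$-invariants are $u^3$ and $1728+u^2$. The fibre $\mathcal E_0$ at $u=0$ has good reduction, after a fixed change of variables over $\mathbf C_v$ if $v\mid6$.

Let $R$ be the ring of power-bounded functions on a closed subdisc centred at 0. If $c_1$ is large enough, the family is an elliptic curve $\mathcal E$ over $R$ that is congruent to $\mathcal E_0$ modulo a constant $\varpi$ with $|\varpi|_v<|p|_v^2$. On the formal group we have $[p](T)=pT+O(T^2)$. So $[p]$ maps $\hat{\mathcal E}(p^{-1}\varpi R)$ bijectively onto $\hat{\mathcal E}(\varpi R)$.

Take a point of $\mathcal E_0[p]$ and lift its reduction modulo $\varpi$ to $\mathcal E(R)$. After correcting the lift by an element of $\hat{\mathcal E}(p^{-1}\varpi R)$, we obtain a $p$-torsion section. The $p^2$ points of $\mathcal E_0[p]$ are distinct modulo $p^{-1}\varpi$, by the injectivity just noted. The $p^2$ sections are therefore distinct. ∎

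**Proposition 4.4.** *For every non-special point $x$,*
$$\|x\|^2\ge\Bigl(\frac16-\frac1p\Bigr)h(x)-G(x,U)-O(\log p).$$

*Proof.* Let $R_x=j^*(j(x))-x$. We claim that for every $v$ and every embedding into $\mathbf C_v$,
$$G_v(x,R_x+U)\ge\sum_a\Bigl(1-\frac1{e_a}\Bigr)\log^+\frac1{|z_a(x)|_v}-3\log\frac1{\rho_v}-2\gamma_v-\log^+|p|_v.\tag{4.3}$$
The divisor $R_x+U$ has degree at most $2n$. So if $|z_a(x)|_v\ge\rho_v$ for all $a$, the claim follows from Proposition 4.1.

Otherwise $|z_a(x)|_v<\rho_v$ for exactly one $a$, and we take $e$, $t_0$ and $\varphi$ as in Lemma 4.3. The Green function of $\mathbf D$ is
$$G_{\mathbf D}(t,t')=-\log|t-t'|_v\quad(v\text{ finite}),\qquad G_{\mathbf D}(t,t')=\log\Bigl|\frac{1-t\bar t'}{t-t'}\Bigr|\quad(v=\infty).$$
For any non-constant analytic map $\varphi_1\colon\mathbf D\to X_v\setminus S_v$, the function $G_v(\varphi_1(t),\varphi_1(t'))-G_{\mathbf D}(t,t')$ is superharmonic in $t$. Proposition 4.1 and the minimum principle give
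$$G_v(\varphi_1(t),\varphi_1(t'))\ge G_{\mathbf D}(t,t')-\gamma_v/n.\tag{4.4}$$

Let $\omega$ run over the $e$-th roots of unity. Suppose first that the points $\varphi(\omega t_0)$ are distinct. Those with $\omega\ne1$ occur in $R_x$. We apply (4.4) to them and use
$$\sum_{\omega\ne1}G_{\mathbf D}(t_0,\omega t_0)\ge(e-1)\log\frac1{|t_0|_v}-\log|e|_v=\Bigl(1-\frac1e\Bigr)\log\frac{\rho_v}{|z_a(x)|_v}-\log|e|_v.$$
For $v=\infty$ we have dropped the non-negative term $\log\frac{1-|t_0|^{2e}}{1-|t_0|^2}$.

Suppose next that two of the points coincide. Since $j$ is étale at that point and $e$ is prime, $\varphi(\omega t)=\varphi(t)$ for all $t$ and $\omega$. So $\varphi(t)=\varphi_1(t^e)$ with $z_a(\varphi_1(t))=rt$, and hence $\varphi_1(0)\in U$. By (4.4),
$$G_v(x,\varphi_1(0))\ge\log\frac{\rho_v}{|z_a(x)|_v}-\frac{\gamma_v}n.$$

In both cases (4.3) follows by applying Proposition 4.1 to the remaining points of $R_x+U$.

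We now sum (4.3) over the places. Since $\frac23+\frac12+1=\frac{13}6$, this gives
$$G(x,R_x+U)\ge\Bigl(\frac{13}6-\frac1p\Bigr)h(x)-O(\log p).$$
Finally, $x+R_x=0$ in $V$, so (2.3) gives $\|x\|^2=-\langle x,R_x\rangle\ge G(x,R_x)-2h(x)$. ∎

## 5. Proof of the main result

By (4.2), the positive terms in (3.2) are small, apart from those in which a point is paired with itself. Since all the terms sum to zero, the negative terms are controlled as well. We use this observation three times.

**Lemma 5.1.** *There is an absolute constant $c\ge1$ such that for $p\ge c$, every non-special $x$ with $h(x)\ge c\log p$ satisfies $\|x\|^2\ge h(x)/8$.*

*Proof.* Let $u\in U$. The points $u$ and $wu$ are cusps or CM points, so they occur in no $T_mx$. They have height $O(\log p)$.

In (3.2) we take $y=u$ and $M=\sqrt N$. We keep the term $z=x$ of the first sum and bound all other terms from above by (4.2). This gives
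$$\theta_{\sqrt N}(x,x)\langle x,u\rangle\ge-O(h(x)).$$
Since $\theta_{\sqrt N}(x,x)\gg N^{1/4}$, equation (2.3) gives $G(x,U)\le O(N^{-1/4}h(x))$. The lemma now follows from Proposition 4.4. ∎

For the rest of this section we assume the hypotheses of Theorem 2.1, with $p$ sufficiently large in terms of $q$ and $\delta$. We suppose that $h(P)>c\log p$ and derive a contradiction. We write
$$s=\#\Omega,\qquad H=\|P\|^2,\qquad D=\sum_{\gamma\in\mathcal G/\mathrm{Stab}(P)}\bar\psi(\gamma)\,\gamma P.$$
By (ii), $D$ is well defined, and $\mathcal G$ acts on it through $\psi$. Let $A$ and $B$ be as in Lemma 3.4.

Every $x\in\Omega$ satisfies $\|x\|^2=H$. By Lemma 5.1 and (2.1), it also satisfies $h(x)+\log p\ll H$. Since $s\le\sqrt p$, Lemma 3.3 gives
$$\sum_{z\in\Omega}\theta_M(x,z)\ll A\sqrt M\qquad(x\in\Omega,\ 0<M\le N).\tag{5.1}$$

**Lemma 5.2.** *We have $\|D\|^2\ge\dfrac B{4A}\,sH$.*

*Proof.* Put $D_0=\sum_{y\in\Omega}y$. By transitivity, $\langle z,D_0\rangle$ has the same value $\lambda=\|D_0\|^2/s$ for all $z\in\Omega$. By (4.1), $0\le\lambda\ll H$.

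Fix $x\in\Omega$ and put $M=N^{1/2-\delta}$. We sum (3.2) over $y\in\Omega\setminus\{x\}$. By (4.2), the terms of the first sum with $z\notin\Omega$ contribute at most $O(sH)$. By (4.2) and (5.1), the second sum, with its factor $M^2/N$, contributes at most $O(sH+AHM^{3/2}N^{-1/2})$. Hence
$$\sum_{z\in\Omega}\theta_M(x,z)\bigl(\lambda-\langle z,x\rangle\bigr)\ge-O\bigl(sH+AHM^{3/2}N^{-1/2}\bigr).$$

As $M\le p$, Lemma 3.3 allows us to replace $\theta_M$ by $\sqrt{M/8}\,\kappa$, with a further error $O(sH)$. Dividing by $\sqrt{M/8}$ and using (i), we get
$$A\lambda\ge\sum_{z\in\Omega}\kappa(x,z)\langle z,x\rangle-O(AHN^{-\delta/2}).$$

The sum on the right is independent of $x$. It therefore equals $1/s$ times the trace of the product of the matrix $\kappa$ and the Gram matrix of $\Omega$. The Gram matrix is positive semi-definite with trace $sH$, so the sum is at least $BH$. By Lemma 3.4, it follows that $\lambda\ge BH/(2A)$ for large $p$.

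Write $D=\sum_xb_xx$ with $|b_x|=1$. By (4.1),
$$\|D\|^2-\|D_0\|^2=\sum_{x\ne y}\bigl(\mathrm{Re}(b_x\bar b_y)-1\bigr)\langle x,y\rangle\ge-O(s^2H/N).$$
Since $\|D_0\|^2=s\lambda$ and $s/N\le N^{-3/4}$, the lemma follows. ∎

**Lemma 5.3.** *Put $\beta(m)=|\langle T_mD,D\rangle|$. Then*
$$\sum_{m\le M}\beta(m)\ll AsH\,M^{3/4}\quad(1\le M\le N^{3/5}),\qquad\sum_{m\ge1}\beta(m)e^{-2\pi m/N}\ll AsH\,N^2.$$

*Proof.* Put
$$\Sigma(M)=\sum_{x,y\in\Omega}\sum_z\theta_M(x,z)\,|\langle z,y\rangle|,$$
so that $\sum_m\beta(m)e^{-2\pi m/M}\le\Sigma(M)$. In (3.2), the sum of the absolute values of the terms is twice the sum of the positive terms. By (4.2) and (5.1), we obtain for $1\le M\le N$
$$\Sigma(M)\ll sH\bigl(AM^{1/2}+AM^{3/2}N^{-1/2}+s+sM^2/N\bigr).\tag{5.2}$$
Taking $M=N$ gives the second assertion. Since $s\le N^{1/4}$, the bound (5.2) also gives the first assertion for $N^{1/2}\le M\le N^{3/5}$.

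Now let $M<N^{1/2}$, so that $M<p$. The description of $\nu_m$ in the proof of Lemma 3.3 gives
$$\sum_{m\le M}\nu_m(x,z)=\lfloor M^{1/2}\kappa(x,z)\rfloor\quad\text{and}\quad\theta_{\sqrt N}(x,z)\ge e^{-2\pi}\lfloor N^{1/4}\kappa(x,z)\rfloor.$$
The first quantity is thus $O(M^{1/2}N^{-1/4})$ times the second. By (5.2),
$$\sum_{m\le M}\beta(m)\ll M^{1/2}N^{-1/4}\,\Sigma(\sqrt N)\ll AsH\,M^{1/2}.\qquad∎$$

*Proof of Theorem 2.1.* Put $Y=N^{1/30}$ and $L=2Y^2$, so that $L<p$. Let $c_k$ be as in Lemma 3.5. We apply $\sum_k(c_k/k)T_k$ to the identity of Lemma 3.2 and pair the result with $D$. By (3.1),
$$\sum_{r\ge1}\frac{\xi(r)}r\langle T_rD,D\rangle=0,\qquad\text{where}\quad\xi(r)=\sum_{a\mid r}\sum_b\frac{c_{ab}}b\,\alpha(br/a).\tag{5.3}$$
Writing $\sigma_0(r)$ for the number of divisors of $r$, we have for all $r$
$$\xi(r)\ll_q\sigma_0(r)(\log N)^3e^{-2\pi r/(LQ)}.\tag{5.4}$$

For $r\le Y$, we replace the exponential in $\alpha$ by 1. This changes $\xi(r)$ by $O_q((\log N)^2Lr/Q)$. By Lemma 3.5, what remains is $\chi(r)\sum_{a\mid r}\mu(a)$ if $\chi$ is not real. If $\chi$ is real, then $\varrho=1$ by (iii), and what remains is twice this. In both cases it vanishes for $1<r\le Y$ and is 1 or 2 for $r=1$.

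Therefore (5.3) implies
$$\|D\|^2\ll_q(\log N)^2\,\frac LQ\sum_{r\le Y}\beta(r)+\sum_{r>Y}\frac{|\xi(r)|}r\beta(r).$$
We estimate the right-hand side by Lemma 5.3 and (5.4).

- The first term is $O_q(AsHN^{-1/3})$.
- By dyadic summation, the range $Y<r\le N^{3/5}$ contributes $O_{q,\epsilon}(AsHN^\epsilon Y^{-1/4})$.
- We have $LQ=2qN^{17/30}\le N/2$. So the range $r>N^{3/5}$ contributes $O_q\bigl(AsHN^3\exp(-N^{1/30}/q)\bigr)$.

Since $Y^{-1/4}=N^{-1/120}$, Lemma 3.4 gives $\|D\|^2\ll_qsHN^{-1/150}$. On the other hand, Lemmata 5.2 and 3.4 give $\|D\|^2\gg sHN^{-1/200}$. As $H>0$, this is a contradiction for large $p$. ∎

## 6. Application: Galois representations of elliptic curves

We need the isogeny estimate of Le Fourn [19, Theorem 5.2], which rests on the period theorem of Gaudron and Rémond. We use it in the following weakened form. Let $E$ be an elliptic curve without complex multiplication over a field of degree $d$. Put $N=p$ if the image of $\rho_{E,p}$ lies in a Borel subgroup, or $N=p^2$ if it lies in the normaliser of a Cartan subgroup. Then
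$$\sqrt N\ll d\,\bigl(h(j(E))+\log2d\bigr).\tag{6.1}$$

*Proof of Theorem 1.1.* Let $\chi$ be a primitive Dirichlet character cutting out $K$. It is either non-real, or quadratic and odd. We may assume that $p$ is large in terms of $K$ and $\epsilon$.

In case (a), the curve $E$ gives a non-special point $P$ of $X_{\rm s}(p)$ or $X_{\rm ns}(p)$ such that $\{P,wP\}$ is stable under $\mathrm{Gal}(\bar F/F)$. We take $\eta=1$. If $\sigma w^iP=P$, then $\sigma$ fixes $j(E)$ and hence $K$. This proves condition (ii) of Theorem 2.1. Condition (iii) holds because $\chi(-p^2)=-1$ when $\chi$ is quadratic.

In case (b), we get a non-special point $P\in X_0(p)(F)$, and $\chi$ is trivial on its stabiliser in the Galois group. There are two possibilities.

- If $wP$ is not conjugate to $P$, then (ii) holds for both values of $\eta$. We choose $\eta$ so that (iii) holds.
- If $wP=\sigma P$, then $j(E')$ is conjugate to $j(E)$, so we may assume that $\chi$ is not real. Since $\sigma^2P=P$, we have $\chi(\sigma)=\pm1$. Both conditions then hold with $\eta=\chi(\sigma)$.

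In all cases the orbit of $P$ has at most $2d$ elements. Suppose that $2d\le N^{1/4-\delta}$. Theorem 2.1 gives $h(j(E))\ll\log p$, and (6.1) gives $N^{1/2}\ll N^{1/4}\log p$. This is impossible for large $p$. Hence $N^{1/4-\delta}<2d$.

Choosing $\delta$ small in terms of $\epsilon$, we conclude that $N\ll_{K,\epsilon}d^{4+\epsilon}$. This proves (a), where $N=p^2$, and (b), where $N=p$. ∎

*Proof of Corollary 1.2.* If $F$ is imaginary quadratic, we take $K=F=\mathbf Q(j(E))$. If $F$ is abelian of odd degree, then $\mathbf Q(j(E))$ contains a cyclic field $K$ of odd prime degree, and there are only finitely many such subfields of $F$.

The curve $E$ has no complex multiplication. Indeed, the field generated by a singular modulus has a real embedding and lies in a generalised dihedral extension of $\mathbf Q$. Its abelian subfields are therefore real and of exponent at most 2, so none of them is $K$.

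For $p$ unramified in $F$, the determinant of $\rho_{E,p}$ is surjective. If $\rho_{E,p}$ is not surjective, then by [26, §2] its image lies in a Borel subgroup, lies in the normaliser of a Cartan subgroup, or has projective image $A_4$, $S_4$ or $A_5$.

The last case does not occur for $p>60[F:\mathbf Q]+1$; see [19, §1.1]. The Cartan case is excluded for large $p$ by Theorem 1.1(a). For $F$ of odd degree, the Borel case is excluded by Theorem 1.1(b). For $F$ imaginary quadratic of class number greater than 1, it is excluded by Momose's theorem [22, Theorem B] that only finitely many primes occur as degrees of isogenies over $F$. ∎

## References

[1] Yu. Bilu and P. Parent, Serre's uniformity problem in the split Cartan case. *Ann. of Math.* (2) **173** (2011), 569–584.

[2] P. Bruin, An approximate spectral representation and explicit bounds for Green functions of Fuchsian groups. arXiv:1205.6306.

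[3] P. Bruin, Explicit bounds on canonical Green functions of modular curves. Preprint, 2012.

[4] I. Chen, The Jacobians of non-split Cartan modular curves. *Proc. London Math. Soc.* (3) **77** (1998), 1–38.

[5] H. Darmon and L. Merel, Winding quotients and some variants of Fermat's last theorem. *J. reine angew. Math.* **490** (1997), 81–100.

[6] B. de Smit and B. Edixhoven, Sur un résultat d'Imin Chen. *Math. Res. Lett.* **7** (2000), 147–153.

[7] B. Dwork and P. Robba, On natural radii of $p$-adic convergence. *Trans. Amer. Math. Soc.* **256** (1979), 199–213.

[8] N. D. Elkies, On elliptic $K$-curves. In: *Modular Curves and Abelian Varieties*, Progr. Math. **224**, Birkhäuser, 2004, 81–91.

[9] J. S. Ellenberg, Galois representations attached to $\mathbf Q$-curves and the generalized Fermat equation $A^4+B^2=C^p$. *Amer. J. Math.* **126** (2004), 763–787.

[10] G. Faltings, Calculus on arithmetic surfaces. *Ann. of Math.* (2) **119** (1984), 387–424.

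[11] E. Florit, Non-split Cartan curves and a characterization of fake elliptic curves. arXiv:2608.03934.

[12] B. H. Gross and D. B. Zagier, Heegner points and derivatives of $L$-series. *Invent. Math.* **84** (1986), 225–320.

[13] H. Iwaniec, *Topics in Classical Automorphic Forms*. Amer. Math. Soc., 1997.

[14] H. Iwaniec and P. Sarnak, The non-vanishing of central values of automorphic $L$-functions and Landau–Siegel zeros. *Israel J. Math.* **120** (2000), 155–177.

[15] J. Jorgenson and J. Kramer, Bounds on canonical Green's functions. *Compos. Math.* **142** (2006), 679–700.

[16] K. Kato, $p$-adic Hodge theory and values of zeta functions of modular forms. *Astérisque* **295** (2004), 117–290.

[17] N. M. Katz and B. Mazur, *Arithmetic Moduli of Elliptic Curves*. Princeton University Press, 1985.

[18] D. Kohen and A. Pacetti, Heegner points on Cartan non-split curves. arXiv:1403.7801.

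[19] S. Le Fourn, Surjectivity of Galois representations associated with quadratic $\mathbf Q$-curves. *Math. Ann.* **365** (2016), 173–214.

[20] P. Lemos, Serre's uniformity conjecture for elliptic curves with rational cyclic isogenies. *Trans. Amer. Math. Soc.* **371** (2019), 137–146.

[21] B. Mazur, Rational isogenies of prime degree. *Invent. Math.* **44** (1978), 129–162.

[22] F. Momose, Isogenies of prime degree over number fields. *Compos. Math.* **97** (1995), 329–348.

[23] D. Mumford, A remark on Mordell's conjecture. *Amer. J. Math.* **87** (1965), 1007–1016.

[24] P. Parent, Heights on squares of modular curves, with an appendix by P. Autissier. arXiv:1606.09553.

[25] A. Selberg, On the estimation of Fourier coefficients of modular forms. *Proc. Sympos. Pure Math.* **8** (1965), 1–15.

[26] J-P. Serre, Propriétés galoisiennes des points d'ordre fini des courbes elliptiques. *Invent. Math.* **15** (1972), 259–331.

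[27] G. Shimura, On the periods of modular forms. *Math. Ann.* **229** (1977), 211–221.

[28] J. H. Silverman, Heights and elliptic curves. In: *Arithmetic Geometry*, Springer, 1986, 253–265.

[29] A. Thuillier, *Théorie du potentiel sur les courbes en géométrie analytique non archimédienne. Applications à la théorie d'Arakelov*. Thesis, Université de Rennes 1, 2005.

[30] G. C. Turcas, On Serre's uniformity question and the Bombieri–Lang conjecture. arXiv:2612.13015.

[31] S. Zhang, Admissible pairing on a curve. *Invent. Math.* **112** (1993), 171–193.
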